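# Numerical homogenization without the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** For elliptic equations with arbitrary bounded measurable coefficients, the known localized finite element spaces with energy error $O(H)$ pay a power of $\log(1/H)$, either in the size of the supports or in the number of shape functions. We determine the true cost. On the standard vertex patches, a bounded number of shape functions suffices in two dimensions. In three or more dimensions, $O(\log\log(1/H))$ shape functions suffice, and this order is necessary. In every dimension there is also a multilevel Galerkin space with error $O(H)$ whose stiffness matrix has only $O(H^{-d})$ nonzero entries.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset(0,1)^d$ be open. A *coefficient* is a measurable symmetric matrix field with $\Lambda^{-1}I\le A\le\Lambda I$. For $f\in L^2(\Omega)$, let $u_f\in H^1_0(\Omega)$ solve $-\operatorname{div}A\nabla u_f=f$. For a subspace $V\subset H_0^1(\Omega)$ put
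$$E(V)=\sup_{\|f\|_{L^2}=1}\ \inf_{v\in V}\|\nabla(u_f-v)\|_{L^2}.$$
Up to constants, $E(V)$ is the energy error of the Galerkin method, and $E(V)^2$ bounds its $L^2$ error.

For smooth problems, classical elements give $E\le CH$ with one function per vertex and $O(H^{-d})$ matrix entries. A basic question of numerical homogenization is whether an arbitrary coefficient admits an equally local coarse model. Gallistl and Peterseim [GP] derived a quasi-local model with logarithmic overhead. They compressed it to $O(H^{-d})$ numbers under an additional homogenization criterion.

### Previous results

The following are known to suffice for $E\le CH$ with general coefficients.

- **Growing supports.** The localized orthogonal decomposition [MP] uses $O(H^{-d})$ functions with supports of diameter $H|\log H|$. Hauck and Peterseim [HP] conjectured the improvement $H|\log H|^{(d-1)/d}$. The underlying local estimate was recently proved by Hauck, Ma and Peterseim [HMP].
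- **Growing local dimension.** On fixed patches, about $|\log H|^{d+1}$ functions per vertex suffice [BL, GGS]. Ma [Ma] lowered the exponent to $d$. The sharp local width estimate, due to Jin (see [HMP]) and reproved in [HMP], lowers it to $d-1$.

Bounded local dimension is known under additional assumptions on the coefficient [BCO, OZ]. Ye [Ye] proved that a construction with bounded supports and bounded local dimension fails if it sees $A$ only on a bounded number of element layers. He left open the *support-only problem*: do such spaces exist if they may depend on all of $A$?

### New results

Let $H=2^{-J}$ with $J\ge2$, and let $\mathcal N_j=2^{-j}\mathbb Z^d\cap[0,2)^d$. Vertices of different levels are regarded as distinct. For $z\in\mathcal N_j$, let $\varphi_z$ be the multilinear hat function on the patch $\omega_z=z+(-2^{-j},2^{-j})^d$.

Section 2 constructs local spaces $X_z$ of finite dimension $N_z$, with ordered bases, by a coarse-to-fine recursion. Let $X_z^n$ be spanned by the first $\min(n,N_z)$ basis functions, and set
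$$V_J=\sum_{z\in\mathcal N_J}\varphi_zX_z,\qquad V_J^n=\sum_{z\in\mathcal N_J}\varphi_zX^n_z .$$
Unless stated otherwise, $c,C>0$ depend only on $d$ and $\Lambda$.

**Theorem A (all dimensions).** For every coefficient and every $J$:

1. $E(V_J)\le CH$, and $N_z\le C\log\log(1/H)$ for all $z\in\mathcal N_J$.
2. $E(V_J^n)\le CH^{1-Ce^{-cn}}$ for all $n\ge0$.
3. $\displaystyle\frac1J\sum_{j=1}^J\frac1{|\mathcal N_j|}\sum_{z\in\mathcal N_j}e^{cN_z}\le C$. In particular, for all but $\varepsilon J$ of the levels $j\le J$, the stiffness matrix of $V_j$ has at most $C\varepsilon^{-1}2^{jd}$ nonzero entries.

**Corollary.** There is also a space with $E\le CH$ spanned by $O(H^{-d})$ functions with supports of diameter $O\big(H(\log\log(1/H))^{1/d}\big)$.

**Theorem B (no overhead in the plane).** Let $d=2$ and let $\Omega$ be Lipschitz. There are $n_0$ and $C$, depending only on $\Lambda$ and $\Omega$, such that $E(V_J^{n_0})\le CH$ for every coefficient and every $J$.

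**Theorem C (sharpness).** Let $d\ge3$ and $\Omega=(0,1)^d$. There are a coefficient $A$ and $c>0$ with the following property. Suppose $n\ge1$ and $16^n\le c\log(1/H)$. If $V\subset H^1_0(\Omega)$ satisfies $\dim V|_T\le n$ on every cell $T$ of the Cartesian mesh of width $H$, then
$$E(V)\ge H^{\,1-16^{-n-1}}.$$
The same holds for scalar coefficients that depend on $H$ and have ellipticity constant depending only on $d$.

Thus, for $d\geq 3$, error $O(H)$ forces $n\ge c\log\log(1/H)$. With a fixed large number $n$ of shape functions, the best uniform convergence order is $1-e^{-\Theta(n)}$. The support-only problem has a positive answer for $d=2$. For $d\ge3$ and sufficiently large contrast, the answer is negative.

Even the double logarithm disappears if supports of several sizes are allowed.

**Theorem D (optimal sparsity).** For every $d$, every coefficient and every $J$, there is a space with $E\le CH$ and a basis whose stiffness matrix has at most $CH^{-d}$ nonzero entries. The basis splits into groups $k=1,\dots,J-1$. Group $k$ has at most $Ck^{d+1}$ functions on each patch $\omega_z$, $z\in\mathcal N_{J-k}$. These depend only on $A$ in the concentric cube of twice the size.

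These are approximation and sparsity results, with all local problems solved exactly. We make no claim about condition numbers or setup cost. The spaces $X_z$ receive global information from coarser levels, which is unavoidable by [Ye].

## 2. The construction and the proof of Theorem A

### 2.1 Local spaces

Functions on $\Omega$ are extended by zero. Write
$$\|v\|_{D,h}^2=\|\nabla v\|_{L^2(D)}^2+h^{-2}\|v\|_{L^2(D)}^2 .$$
For an open cube $Q$, let $\mathcal H(Q)$ be the closure in $H^1(Q)$ of the restrictions of those $v\in H_0^1(\Omega)$ that are $A$-harmonic in $Q\cap\Omega$. If $v\in\mathcal H(Q)$ and $\eta$ is Lipschitz and vanishes outside $Q$, then $\eta v\in H^1_0(Q\cap\Omega)$. Singular values are denoted by $s_1\ge s_2\ge\cdots$.

**Lemma 1.** Let $Q\subset Q'$ be cubes, with $Q'$ of side at most $8h$ and $\operatorname{dist}(Q,\partial Q')\ge h/k$, where $k\ge1$. In the norms $\|\cdot\|_{\cdot,h}$, the restriction $R:\mathcal H(Q')\to\mathcal H(Q)$ satisfies $\|R\|\le1$ and $s_{m^d+1}(R)\le Ck/m$.

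*Proof.* Caccioppoli's inequality gives $\|v\|_{Q,h}\le Ckh^{-1}\|v\|_{L^2(Q')}$. Divide $Q'$ into $m^d$ equal cubes. If $v$ has mean zero on each of them, then $\|v\|_{L^2(Q')}\le Chm^{-1}\|\nabla v\|_{L^2(Q')}$. Apply the min–max principle. ∎

For $z\in\mathcal N_j$ and $h=2^{-j}$, put
$$Q_z=z+(-2h,2h)^d,\qquad \mathcal H_z=\mathcal H(Q_z),\qquad\|\cdot\|_z=\|\cdot\|_{Q_z,h}.$$
For $j\ge1$, the *parent* of $z$ is $z'=2h\lfloor z/2h\rfloor\in\mathcal N_{j-1}$. Every vertex has $2^d$ children. We have $Q_z\subset Q_{z'}$ and $\operatorname{dist}(Q_z,\partial Q_{z'})\ge h$.

Let $R_z:\mathcal H_{z'}\to\mathcal H_z$ be the restriction, and put $T_z=\kappa R_z$ with $\kappa=2^{2+d/2}$. By Lemma 1,
$$s_i(T_z)\le\gamma_i:=Ci^{-1/d}.$$

Define positive operators on $\mathcal H_z$ by $M_z=I$ at level zero and
$$M_z=\max\Big(I,\ \big(T_zM_{z'}^2T_z^*\big)^{1/2}\Big).\tag{1}$$
The maximum is taken in the sense of functional calculus. Since $T_z$ is compact, $M_z-I$ has finite rank $N_z$. Let $X_z$ be its range, with a basis of eigenvectors of $M_z$ for the eigenvalues $\mu_{z,1}\ge\dots\ge\mu_{z,N_z}>1$. Put $\mu_{z,i}=1$ for $i>N_z$.

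Each vertex therefore solves one eigenproblem of the type used in [BL], on a patch of fixed relative size. The new feature is the weight $M_{z'}$ inherited from the parent.

### 2.2 The error estimate

Let $u=u_f$, and let $u_z\in H^1_0(Q_z\cap\Omega)$ solve the equation on $Q_z\cap\Omega$ with the same right-hand side. Then $\|u_z\|_z\le Ch\|f\|_{L^2(Q_z)}$.

On $Q_z$, the functions $v_z=u-u_z$ and $g_z=u_{z'}-u_z$ belong to $\mathcal H_z$. At level zero $v_z=0$, because $Q_z\supset\Omega$. For $j\ge1$, bounded overlap gives
$$v_z=R_zv_{z'}+g_z,\qquad\sum_{z\in\mathcal N_j}\big(\|u_z\|_z^2+\|g_z\|_z^2\big)\le C4^{-j}\|f\|_{L^2}^2.\tag{2}$$

By (1), $\|M_z^{-1}\|\le1$ and $\|M_z^{-1}T_zM_{z'}\|\le1$. Hence
$$\|M_z^{-1}v_z\|_z\le\kappa^{-1}\|M_{z'}^{-1}v_{z'}\|_{z'}+\|g_z\|_z.$$
Let $\beta_j^2=\sum_{z\in\mathcal N_j}\|M_z^{-1}v_z\|_z^2$. Since $2^{d/2}/\kappa=1/4$, we obtain $\beta_j\le\beta_{j-1}/4+C2^{-j}\|f\|_{L^2}$. Therefore
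$$\beta_J\le CH\|f\|_{L^2}.$$

Let $\xi_z$ be the orthogonal projection of $v_z$ onto $X_z^n$. Then $\|v_z-\xi_z\|_z\le\mu_{z,n+1}\|M_z^{-1}v_z\|_z$. Moreover,
$$u-\sum_{z\in\mathcal N_J}\varphi_z\xi_z=\sum_{z\in\mathcal N_J}\varphi_z(u_z+v_z-\xi_z).$$
Using $\|\nabla(\varphi_zv)\|_{L^2}\le C\|v\|_z$ and bounded overlap, we conclude that
$$E(V_J^n)\le CH\max_{z\in\mathcal N_J}\mu_{z,n+1},\qquad E(V_J)\le CH.\tag{3}$$

### 2.3 Counting the eigenvalues

The next lemma is the key estimate. Comparing determinants across scales goes back to dimension bounds for harmonic functions [LW]; see also [HMP]. We apply the comparison to every tail of the spectrum, which yields geometric decay in $n$.

**Lemma 2.** Let $b=2+\sum_i(1+\log\gamma_i)_+<\infty$ and $\vartheta=1-1/b$. Along every chain $z_0,\dots,z_J$ of successive children, and for every $n\ge0$,
$$\sum_{j=1}^J(N_{z_j}-n)_+\le bJ\vartheta^n,\qquad\log\mu_{z_J,n+1}\le b^2J\vartheta^n .$$

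*Proof.* Write $j$ for $z_j$ in subscripts. Put
$$Y_{j,n}=\sum_{i>n}\log\mu_{j,i},\qquad S_n=\sum_{j=1}^J(N_j-n)_+ .$$
If $N_j\le n$, then $Y_{j,n}=0\le Y_{j-1,n}$.

Otherwise let $m=N_j-n$, and let $\Pi$ be the orthogonal projection onto $X^n_{j-1}$. It has rank at most $n$, so
$$\mu_{j,n+l}=s_{n+l}(T_jM_{j-1})\le s_l\big(T_jM_{j-1}(I-\Pi)\big),\qquad1\le l\le m.$$
Also $s_l(M_{j-1}(I-\Pi))\le\mu_{j-1,n+l}$. Horn's inequality $\prod_{l\le m}s_l(TS)\le\prod_{l\le m}s_l(T)s_l(S)$ now gives
$$Y_{j,n}\le Y_{j-1,n}+\sum_{l\le m}\log\gamma_l\le Y_{j-1,n}+b-m .$$

Sum over $j$ and use $Y_{0,n}=0$:
$$Y_{J,n}+S_n\le b\,\#\{j:N_j>n\}=b\,(S_n-S_{n+1}).$$
It follows that $S_0\le bJ$, that $S_{n+1}\le\vartheta S_n$, and that $\log\mu_{J,n+1}\le Y_{J,n}\le bS_n$. ∎

**Proof of Theorem A.** If $bJ\vartheta^n<1$, Lemma 2 gives $N_{z_J}\le n$. Together with (3), this proves part 1. The second bound of Lemma 2 and (3) prove part 2.

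For part 3, choose $c$ with $e^c\vartheta<1$. Along every chain,
$$\sum_{j=1}^Je^{cN_{z_j}}\le J+\sum_{n\ge0}e^{c(n+1)}bJ\vartheta^n\le CJ.$$
Now average over $z_J\in\mathcal N_J$. The stiffness matrix of $V_j$ has at most $3^d\sum_zN_z^2$ nonzero entries, so the last assertion follows from Markov's inequality. ∎

**Proof of the Corollary.** We may assume that $H$ is small. Use the construction at mesh width $\ell H$, where $\ell$ is a power of two with $\ell^d\approx\log\log(1/H)$.

By Lemma 1, $\ell^d$ additional functions approximate every $e\in\mathcal H_z$ on $\omega_z$ with error $C\ell^{-1}\|e\|_z$. We apply this to $e=v_z-\xi_z$.

If $u_z$ has mean zero on each of $\ell^d$ equal subcubes of $Q_z$, testing its equation with $u_z$ gives $\|u_z\|_z\le CH\|f\|_{L^2(Q_z)}$. So the map $f\mapsto u_z$ has $s_{\ell^d+1}\le CH$, and another $\ell^d$ functions approximate every $u_z$ with this error.

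The enlarged space has error $CH$ and dimension at most $C\ell^d(\ell H)^{-d}=CH^{-d}$. ∎

## 3. The plane: proof of Theorem B

In two dimensions, a single finite-dimensional space approximates the harmonic functions coming from all larger scales. This is a uniform Taylor theorem, in the spirit of Bers's formal powers.

**Proposition 3.** Let $A$ be a coefficient on $\mathbb R^2$ and let $r>0$. There is a space $\mathcal P\subset H^1(B_r)$ with $\dim\mathcal P\le C$ such that, for every $R\ge r$ and every $A$-harmonic $v\in H^1(B_R)$,
$$\inf_{p\in\mathcal P}\|v-p\|_{B_r,r}\le C(r/R)^4\|v\|_{B_R,R}.$$

We use three standard facts [AIM, Chapters 3, 5 and 16].

**(F1)** There are $\mu,\nu$ with $|\mu|+|\nu|\le k(\Lambda)<1$, vanishing where $A=I$, such that the $A$-harmonic functions on a disc are the real parts of the $H^1_{\rm loc}$ solutions of
$$F_{\bar\zeta}=\mu F_\zeta+\nu\overline{F_\zeta}.\tag{4}$$
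The imaginary part also solves a uniformly elliptic equation, and $|\nabla\operatorname{Im}F|=|A\nabla\operatorname{Re}F|$.

**(F2)** Every solution of (4) factors as $h\circ\psi$. Here $h$ is holomorphic, and $\psi$ is a $K(\Lambda)$-quasiconformal homeomorphism of $\mathbb C$ with $\psi(0)=0$. The map $\psi$ is conformal on open sets where $\mu=\nu=0$.

**(F3)** Such maps satisfy $|\psi(\zeta)|\le C(|\zeta|/|\zeta'|)^{1/K}|\psi(\zeta')|$ for $|\zeta|\le|\zeta'|$.

*Proof of Proposition 3.* Fix an integer $m=m(\Lambda)$ with $m+1\ge4K$. In Steps 1–3 we assume that $A=I$ near $0$ and near infinity. Solutions of (4) are then holomorphic near $0$.

*Step 1: generalized polynomials.* Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. For a complex polynomial $q$ of degree at most $m$, the equation
$$\omega=\mu(q'+\mathcal S\omega)+\nu\overline{(q'+\mathcal S\omega)}$$
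has a unique solution in $L^2$, because $\mathcal S$ is an isometry. The solution has compact support. Thus $F_q=q+\mathcal C\omega$ solves (4), and $F_q-q\to0$ at infinity. The functions $F_q$ form a real vector space $\mathcal F$ of dimension $2m+2$.

In the factorization $F_q=h\circ\psi$, the map $\psi$ is conformal near infinity and so grows linearly. Hence $h$ is a polynomial of degree at most $m$. Since $\psi$ is conformal near $0$, no nonzero element of $\mathcal F$ vanishes there to order $m+1$. Taking the Taylor coefficients of order at most $m$ is therefore a bijection $\mathcal F\to\mathbb C^{m+1}$. Let $\mathcal P=\operatorname{Re}\mathcal F|_{B_r}$.

*Step 2: the Taylor polynomial is uniformly bounded.* Rescale so that $R=1$. Write $v=\operatorname{Re}F$, with $\operatorname{Im}F$ of mean zero. Local boundedness gives
$$S:=\sup_{B_{1/2}}|F|\le C\|v\|_{B_1,1}.$$
Choose $F_*=h\circ\psi\in\mathcal F$ so that $G=F_*-F$ vanishes to order at least $m+1$ at $0$. Normalize $\min_{|\zeta|=1/2}|\psi(\zeta)|=1$. By (F3), $\psi(B_c)\subset B_1\subset\psi(B_{1/2})$ for some $c=c(\Lambda)$.

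Choose $t\in[1/2,1]$ at distance at least $1/(4m+4)$ from the moduli of all roots of $h$. Comparing linear factors gives
$$\sup_{B_1}|h|\le(8m+9)^m\min_{|w|=t}|h(w)|.$$
This is trivial if $h=0$.

We claim that the minimum is at most $S$. Otherwise $|F|<|F_*|$ on the Jordan curve $\psi^{-1}(\{|w|=t\})$, which surrounds $0$. Then $G$ has the same winding number along this curve as $F_*$, which is at most $m$. But $G$ also solves (4). By (F2) and the argument principle, its winding number is at least $m+1$. This proves the claim, and hence $|G|\le CS$ on $B_c$.

*Step 3: decay.* Factor $G=g\circ\tilde\psi$ with $\min_{|\zeta|=c}|\tilde\psi(\zeta)|=1$. Then $|g|\le CS$ on $B_1$, and $g$ vanishes to order at least $m+1$ at $0$. The Schwarz lemma and (F3) give
$$|G(\zeta)|\le CS|\zeta|^{(m+1)/K}\le CS|\zeta|^4\qquad(\zeta\in B_c).$$
If $2r\le c$, Caccioppoli's inequality proves the assertion with $p=\operatorname{Re}F_*$. Otherwise take $p=0$.

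*Step 4: general coefficients.* Let $A_\varepsilon=A$ on $B_{1/\varepsilon}\setminus B_\varepsilon$ and $A_\varepsilon=I$ elsewhere. Take orthonormal bases $(e_i^\varepsilon)_{i\le 2m+2}$ of the corresponding spaces $\mathcal P_\varepsilon$, padded with zeros if necessary. Along a sequence $\varepsilon\to0$, we have $e_i^\varepsilon\rightharpoonup e_i$ in $H^1(B_r)$. Let $\mathcal P=\operatorname{span}\{e_i\}$.

Given $R$ and $v$, let $v_\varepsilon$ be $A_\varepsilon$-harmonic in $B_R$ with the trace of $v$. For small $\varepsilon$,
$$\|\nabla(v_\varepsilon-v)\|_{L^2(B_R)}\le C\|\nabla v\|_{L^2(B_\varepsilon)}\to0.$$
Hence $v_\varepsilon-\sum_i(v_\varepsilon,e^\varepsilon_i)e_i^\varepsilon\rightharpoonup v-\sum_i(v,e_i)e_i$. The constants in Steps 1–3 do not depend on $\varepsilon$, so weak lower semicontinuity finishes the proof. ∎

**Proof of Theorem B.** Constants may now depend on $\Omega$. Fix $z\in\mathcal N_J$ with $Q_z\cap\Omega\ne\emptyset$, and let $z_0,\dots,z_J=z$ be its chain of ancestors. Then $Q_z\subset B(z,3H)$ and $B(z,2^{-j})\subset Q_{z_j}$.

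Near $\partial\Omega$, flatten the boundary in one of finitely many bi-Lipschitz charts and use odd reflection. This provides a constant $c_0(\Omega)>0$ and a uniformly elliptic extension $\tilde A$ of $A$, independent of $j$, with the following property. Whenever $3H\le c_02^{-j}$, every $v\in\mathcal H_{z_j}$ extends from $B(z,c_02^{-j})\cap\Omega$ to an $\tilde A$-harmonic function on that ball. The scaled norm of the extension is at most $C\|v\|_{z_j}$.

Apply Proposition 3 to $\tilde A$, with centre $z$ and $r=3H$. Restrict $\mathcal P$ to $Q_z\cap\Omega$ and project it orthogonally onto the closed subspace $\mathcal H_z$ of $H^1(Q_z\cap\Omega)$. We obtain $\mathcal P_z\subset\mathcal H_z$, of dimension at most $n_0(\Lambda,\Omega)$, with
$$\operatorname{dist}(v|_{Q_z},\mathcal P_z)\le C\,16^{-(J-j)}\|v\|_{z_j}\qquad(v\in\mathcal H_{z_j},\ 0\le j\le J).\tag{5}$$
For the remaining indices, where $3H>c_02^{-j}$, the difference $J-j$ is bounded and (5) is trivial.

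By (1), $M_y^2\le I+T_yM_{y'}^2T_y^*$ for every vertex $y$. Iteration gives
$$M_z^2\le\sum_{j=0}^JT_{J,j}T_{J,j}^*,$$
where $T_{J,j}$ is $8^{J-j}$ times the restriction $\mathcal H_{z_j}\to\mathcal H_z$. For a unit vector $\xi\perp\mathcal P_z$, (5) gives $\|T_{J,j}^*\xi\|\le C2^{-(J-j)}$. Thus $\|M_z\xi\|\le C$, and so $\mu_{z,n_0+1}\le C$. Now use (3). ∎

## 4. The lower bound: proof of Theorem C

We construct about $\log\log(1/H)$ solutions supported in disjoint horns. All the horns end in the same cell. Each solution has a distant source that is very small compared with its energy in that cell.

Such solutions require a failure of unique continuation. The frequency-doubling mechanism below is due to Pliś [Pl] and Miller [Mi]. Filonov [Fi] constructed compactly supported eigenfunctions by a related method. We need a version with a variable weight, and we prove it in full.

### 4.1 A solution supported in a tube

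Call a function $u$ and a vector field $\sigma$ a *$\rho$-pair* if, almost everywhere,
$$\sigma\cdot\nabla u\ge c\rho|\nabla u|^2,\qquad|\sigma|\le C\rho|\nabla u|.$$
For a $1$-pair, put $e=\nabla u$ and define
$$A=I-\frac{e\otimes e}{|e|^2}+\frac{\sigma\otimes\sigma}{\sigma\cdot e},\tag{6}$$
with $A=I$ where $e=0$. Then $A\nabla u=\sigma$, and $A$ is symmetric and positive definite. By homogeneity and compactness, its ellipticity constant depends only on $c$ and $C$.

Under a locally bi-Lipschitz map $\Phi$, we transport functions by composition and fields by the Piola transform $\sigma\mapsto D\Phi\,\sigma/|\det D\Phi|$. The divergence is then divided by $|\det D\Phi|$.

**Lemma 4.** There are $\delta\in(0,1)$ and $u\in W^{2,\infty}_{\rm loc}(\mathbb R^2_y\times\mathbb R_t)$ such that, with $\alpha=\delta/32$:

1. $u=0$ for $|y|\ge2$, and $|u|+|\nabla u|+|\nabla^2u|\le Ce^{\alpha t}$.
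2. $u=e^{\alpha t}\phi(y)$ for $|y|\le1$, where $\phi$ is a nonzero polynomial.
3. For every locally Lipschitz $\rho(t)>0$ with $0\le\rho'/\rho\le\delta$, there is a divergence-free field $\sigma$ such that $(u,\sigma)$ is a $\rho$-pair.

All constants are absolute.

*Proof.* On $1\le|y|<2$ use coordinates $(s,\theta,t)$ with $y=(2-s)(\cos\theta,\sin\theta)$ and $0<s\le1$. In Steps 1 and 2, gradients and divergences are taken in these flat coordinates.

*Step 1: frequency doubling.* Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-3/4,3/4]$. Let $L\ge1$ be large and $P=10L$. For $n\ge0$, put $\xi_n=\theta$ if $n$ is even and $\xi_n=t$ if $n$ is odd. Define
$$\ell_n=n+\log_2s,\qquad a_n(s)=\chi(\ell_n)s^Pe^{-L\ell_n^2},\qquad b_n=2^{-n}a_n'(s)\sin(2^n\xi_n).$$
For any function $b$, the field $D_nb=(\partial_{\xi_n}b)e_s-(\partial_sb)e_{\xi_n}$ is divergence free. Set
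$$U=\sum_na_n(s)\cos(2^n\xi_n),\qquad\Sigma=\sum_nD_nb_n.$$
At each $s$, at most two consecutive terms are nonzero. Where $|\ell_n|\le3/4$,
$$p_n:=\frac{sa_n'}{a_n}=P-\frac{2L\ell_n}{\log2}\in[7L,13L],$$
$$q_n:=\frac{s^2a_n''}{a_n}=p_n^2-p_n-\frac{2L}{(\log2)^2}\in[1,169L^2].$$
Put $\lambda_n=s^{P-1}e^{-L\ell_n^2}$. In this range of $s$, the $n$th terms of $\nabla U$ and $\Sigma$ have $(s,\xi_n)$-components
$$\lambda_n\big(p_n\cos,\,-2^{\ell_n}\sin\big)\quad\text{and}\quad\lambda_n\big(p_n\cos,\,-2^{-\ell_n}q_n\sin\big),\tag{7}$$
where the trigonometric functions are evaluated at $2^n\xi_n$.

Call $s$ *mixing* if two indices satisfy $|\ell_n|\le3/4$. For such $s$, (7) shows that $\Sigma$ equals $\nabla U$ multiplied by a diagonal matrix. Its entries are bounded above and below by positive constants.

If $s$ is not mixing, one index $n$ has $|\ell_n|\le1/4$, and all others have $|\ell|\ge3/4$. The two vectors in (7) have scalar product at least $\lambda_n^2$ and lengths at most $CL^2\lambda_n$. The other term contributes vectors of length at most $CL^2e^{-L/2}\lambda_n$. Here $C$ is independent of $L$. Fix $L$ so large that $\Sigma\cdot\nabla U\ge\lambda_n^2/2$.

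Thus $(U,\Sigma)$ is a $1$-pair everywhere, and $|\nabla U|\ge cs^{P-1}$ when $s$ is not mixing.

*Step 2: inserting the weight.* To leave the critical points of $U$ undisturbed, we use the modified axial variable
$$\tau=t-\sum_{n\text{ odd}}\chi(\ell_n)\,2^{-n-1}\sin(2^{n+1}t).$$
It satisfies $|\tau-t|\le1$ and $|\nabla\tau|\le C$, and $\tau=t$ near $s=1$. We claim that
$$|\nabla\tau|\Big(|U|+\sum_n|b_n|\Big)\le C|\nabla U|.\tag{8}$$
The bracket is at most $Cs^P$, which proves (8) when $s$ is not mixing. If $s$ is mixing, let $n$ be the active odd index. Then $|\nabla\tau|=2\sin^2(2^nt)$ and $|\partial_tU|\ge cs^{P-1}|\sin(2^nt)|$, so (8) holds again.

Put $w(t)=\rho(t)e^{\alpha t}$, so that $\alpha\le w'/w\le2\delta$. Define
$$u=e^{\alpha\tau}U,\qquad\sigma=\sum_nD_n\big(w(\tau)b_n\big).$$
Then $\operatorname{div}\sigma=0$. By (8),
$$|e^{-\alpha\tau}\nabla u-\nabla U|+|w(\tau)^{-1}\sigma-\Sigma|\le C\delta|\nabla U|,$$
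with $C$ independent of $\delta$. For a sufficiently small fixed $\delta$, $(u,\sigma)$ is therefore a $\rho$-pair. Transport to the coordinates $(y,t)$ preserves both properties.

*Step 3: the core.* For $|y|\le1$ let
$$\phi(y)=y_1\Big(1+\tfrac{P+1}2(1-|y|^2)\Big),\qquad W(t)=\int_{-\infty}^tw,$$
and define
$$u=e^{\alpha t}\phi,\qquad\sigma=(w\nabla\phi,\,-W\Delta\phi).$$
This field is divergence free. We have $w/(2\delta)\le W\le w/\alpha$. Moreover $-\Delta\phi=4(P+1)y_1$ has the sign of $\phi$ and comparable size. Hence $(u,\sigma)$ is a $\rho$-pair in the core.

At $|y|=1$, both definitions give
$$u=e^{\alpha t}\cos\theta,\qquad\partial_{|y|}u=-Pe^{\alpha t}\cos\theta,\qquad\sigma\cdot(y,0)=-Pw\cos\theta.$$
So $u$ is $C^1$ and $\sigma$ is divergence free across this interface. As $s\to0$, the derivatives of $u$ of order $k\le2$ are $O(e^{\alpha t}s^{P-k})$, and $\sigma=O(ws^{P-1})$. Extend both by zero to $|y|\ge2$. ∎

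### 4.2 Disjoint horns

**Lemma 5.** Let $Z_j=\exp(4^j)$. There are a coefficient $A_*$ on $\mathbb R^3$ and functions $u_j\in H^1_0((0,8Z_j)^3)$, $j\ge3$, vanishing outside pairwise disjoint open sets, such that $f_j=-\operatorname{div}A_*\nabla u_j$ belongs to $L^2(\mathbb R^3)$ and
$$\|f_j\|_{L^2}\le CZ_j^{-3/8},\qquad\|\nabla u_j\|_{L^2((0,1)^3)}\ge c\,2^{-j/2}.$$

*Proof.* *Geometry.* For $0<x_3\le Z_j$ set
$$r_j(x_3)=2^{-j}x_3\max(1,\log x_3)^{1/2},\qquad t(x_3)=\frac2\delta\int_1^{x_3}\frac{dx}{r_j(x)}.$$
Then $0<r_j'\le2$ and $r_j(Z_j)=Z_j$. The variable $t$ ranges over $(-\infty,t_j]$, where
$$t_j=\frac2\delta\,2^j(2^{j+1}-1),\qquad\text{so that}\quad e^{\alpha t_j}\le Z_j^{1/8}.$$
Put $\rho(t)=r_j(x_3(t))$, continued as a constant for $t>t_j$. Since $dx_3/dt=\delta\rho/2$, we have $0\le\rho'/\rho\le\delta$. Let $(u,\sigma)$ be given by Lemma 4, and define
$$\Phi(y,t)=\big(\rho(t)\,(y+(6,6)),\ x_3(t)\big).$$
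For $|y|\le2$, the matrix $\rho^{-1}D\Phi$ is triangular with diagonal $(1,1,\delta/2)$ and bounded entries. Its inverse is therefore bounded too. Consequently $\Phi$ transports $\rho$-pairs to $1$-pairs, with constants independent of $j$.

The $j$th *horn* is $\Phi(\{|y|<2,\ t<t_j\})$. Its points satisfy $4r_j(x_3)<x_1,x_2<8r_j(x_3)$. Since $r_{j+1}=r_j/2$, the horns are disjoint. The $j$th horn lies in $(0,8Z_j)^3$.

*The wide end.* Take smooth cutoffs $0\le\eta_1(t),\eta_2(t)\le1$, of fixed shape. Let $\eta_1$ fall from $1$ to $0$ on $[t_j-3,t_j-2]$, and let $\eta_2$ do so on $[t_j-2,t_j-1]$. Put
$$\tilde u=\eta_2u,\qquad\tilde\sigma=\eta_1\sigma+(1-\eta_1)\rho\nabla\tilde u.$$
This is again a $\rho$-pair. The divergence of $\tilde\sigma$ is supported in $\{|y|\le2,\ t_j-3\le t\le t_j-1\}$. On this set $\rho\approx Z_j$ and $|\operatorname{div}\tilde\sigma|\le C\rho e^{\alpha t_j}$.

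Let $(u_j,\sigma_j)$ be the transported pair, extended by zero, and let $f_j=-\operatorname{div}\sigma_j$ away from the origin. Then
$$\|f_j\|_{L^2}^2=\int\frac{|\operatorname{div}\tilde\sigma|^2}{\det D\Phi}\le CZ_j^{-1}e^{2\alpha t_j}\le CZ_j^{-3/4}.$$

*The tip.* The function $u_j$ is bounded and is locally Lipschitz away from the origin. Also
$$\int\big(|\nabla u_j|^2+|\sigma_j|^2\big)\le C\int_{-\infty}^{t_j}\rho e^{2\alpha t}\,dt<\infty.$$
A point has zero capacity. Hence $u_j\in H^1(\mathbb R^3)$, and $-\operatorname{div}\sigma_j=f_j$ holds on all of $\mathbb R^3$.

Define $A_*$ by (6) in each horn, and let $A_*=I$ elsewhere. Finally, $\Phi$ maps $\{|y|<1,\ -1<t<0\}$ into $(0,1)^3$, and $\rho\approx2^{-j}$ there. This region contributes at least $c2^{-j}$ to $\int|\nabla u_j|^2$. ∎

### 4.3 Proof of Theorem C

For $J\ge4$ put $i=\lfloor J/2\rfloor$ and
$$x^J=2^{-i}(1,\,1+J-2i,\,1),\qquad \mathcal D_J=x^J+(0,2^{-i})^3.$$
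These cubes are disjoint and lie in $(0,1)^3$. The point $x^J$ is a vertex of the mesh of width $2^{-J}$. Let $A_3(x)=A_*(2^J(x-x^J))$ on $\mathcal D_J$, and $A_3=I$ elsewhere. On $\Omega=(0,1)^3\times(0,1)^{d-3}$ set $A(x,x'')=\operatorname{diag}(A_3(x),I)$.

Fix $H$ and $n$ as in the theorem. Taking $c$ small makes $H$ small. Let $m$ be the largest integer with $8Z_m\le H^{-1/2}$. Then $4^m\ge\frac1{16}\log(1/H)$. The $2n$ indices $m-2n<j\le m$ satisfy
$$4^j\ge\tfrac14\,16^{-n}\log(1/H)\ge\frac1{4c}.\tag{9}$$
In particular they are all large.

For these indices, $u_j((x-x^J)/H)$ belongs to $H^1_0(\mathcal D_J)$. Normalize it to a function $\hat u_j$ with $\|\nabla\hat u_j\|_{L^2(T_0)}=1$, where $T_0=x^J+(0,H)^3$. Put
$$w_j=\hat u_j(x)\,\eta(x''),\qquad\eta(x'')=\prod_l\sqrt2\sin(\pi x''_l).$$
For $d=3$, omit all factors involving $x''$. The source of $w_j$ is
$$F_j=\big(-\operatorname{div}A_3\nabla\hat u_j+(d-3)\pi^2\hat u_j\big)\eta.$$
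The energy estimate bounds $\|\hat u_j\|_{L^2}$ by $C\|\operatorname{div}A_3\nabla\hat u_j\|_{L^2}$. So Lemma 5, scaling and (9) give, for small $c$,
$$\|F_j\|_{L^2}\le CH^{-1}2^{j/2}e^{-3\cdot4^j/8}\le\tfrac12H^{-1}e^{-4^j/4}\le\tfrac12H^{-1+16^{-n-1}}.\tag{10}$$

Consider a cell $T=T_0\times T''$. The horns are disjoint, so the Gram matrix of the $2n$ fields $\nabla w_j$ in $L^2(T)$ is at least $\|\eta\|^2_{L^2(T'')}I$. We use only half of this bound.

If $2n$ vectors have Gram matrix at least $\gamma I$, their squared distances to any space of dimension at most $n$ sum to at least $n\gamma$. Apply this to the space $\nabla V|_T$ and sum over $T''$:
$$\sum_j\inf_{v\in V}\|\nabla(w_j-v)\|_{L^2(\Omega)}^2\ge\frac n2.$$
Hence some $w_j$ has approximation error at least $1/2$. With (10), this gives $E(V)\ge H^{1-16^{-n-1}}$.

For the scalar statement we use the theorem of Marino and Spagnolo [MS]. It provides scalar coefficients, with ellipticity constant depending only on $d$ and $\Lambda$, whose solutions converge weakly in $H_0^1$ to those of $A$ for every right-hand side. Apply it to the sources $F_j$. The least eigenvalue of a Gram matrix is lower semicontinuous under weak convergence. For fixed $H$, only finitely many cells and indices occur. So one of these scalar coefficients retains half of each Gram bound, which is all that the argument used. ∎

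## 5. Optimal sparsity: proof of Theorem D

We let the local dimension grow on coarser levels, as in variable-order panel clustering [Sa]. We combine this with cutoffs whose transition layers have width $H$ on every level. Harmonicity then makes most interactions between levels vanish exactly.

For $z\in\mathcal N_j$ with $1\le j\le J$, put $k=J-j$ and $h=2^kH$. Let $\chi_z$ be the sum of the hat functions $\varphi_y$ over all descendants $y\in\mathcal N_J$ of $z$. Then $\chi_z=1$ on $z+[0,h-H]^d$, and $\chi_z=0$ outside $z+(-H,h)^d\subset\omega_z$. Moreover $0\le\chi_z\le1$ and $|\nabla\chi_z|\le C/H$.

For $y\in\mathcal N_J$ with ancestors $y_j$, telescoping gives $u=u_y+\sum_{j=1}^Jg_{y_j}$. Multiply by $\varphi_y$ and sum:
$$u=\sum_{y\in\mathcal N_J}\varphi_yu_y+\sum_{j=1}^J\sum_{z\in\mathcal N_j}\chi_zg_z.\tag{11}$$

For $k\ge1$, factor the restriction $\mathcal H_z\to\mathcal H(\omega_z)$ into $k$ restrictions between concentric cubes with gaps $h/k$. This is the iteration used in [BH, BL]. By Lemma 1, each factor has norm at most $1/8$ on a subspace of codimension $Ck^d$. So there is $W_z\subset\mathcal H(\omega_z)$ with
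$$\dim W_z\le Ck^{d+1},\qquad\inf_{\xi\in W_z}\|g-\xi\|_{\omega_z,h}\le8^{-k}\|g\|_z\quad(g\in\mathcal H_z).$$
The space $W_z$ depends only on $A|_{Q_z}$. For $k=0$ take $W_z=\{0\}$.

Let $V=\sum_{j=1}^J\sum_{z\in\mathcal N_j}\chi_zW_z$. Choose bases of the spaces $W_z$, and extract a basis of $V$ from the resulting products $\chi_z\xi$.

*Error.* By (2), the first sum in (11) has energy norm at most $CH\|f\|_{L^2}$. We have $\|\nabla(\chi_zv)\|_{L^2}\le C2^k\|v\|_{\omega_z,h}$. By (2) and bounded overlap, level $J-k$ is therefore approximated with error at most
$$C\,2^k\cdot8^{-k}\cdot2^kH\|f\|_{L^2}=C2^{-k}H\|f\|_{L^2}.$$
Summing over $k$ gives $E(V)\le CH$.

*Sparsity.* Consider basis functions $\chi_z\xi$ and $\chi_{\tilde z}\tilde\xi$ in groups $k\ge\tilde k$. Their stiffness entry vanishes if $\chi_z=0$ on $\omega_{\tilde z}$. It also vanishes if $\chi_z=1$ there, because $\xi$ is $A$-harmonic and $\chi_{\tilde z}\tilde\xi\in H^1_0(\omega_{\tilde z}\cap\Omega)$.

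The remaining patches $\omega_{\tilde z}$ lie within distance $CH$ of the boundary of $z+[0,h]^d$. For each $z$ there are at most $C2^{(k-\tilde k)(d-1)}$ of them. The number of nonzero entries is thus at most
$$C\sum_{k\ge1}H^{-d}2^{-kd}k^{d+1}\sum_{\tilde k=1}^k2^{(k-\tilde k)(d-1)}\tilde k^{d+1}\le CH^{-d}\sum_{k\ge1}2^{-k}k^{d+1}\le CH^{-d}.\qquad∎$$
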